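\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Val}{\mathit{Val}}

\begin{document}

\title{An optimal approximation algorithm for\\ multi-stage stochastic facility location}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that multi-stage stochastic metric facility location has the same
approximation threshold as its non-stochastic counterpart: the root
$\alpha=1.463\ldots$ of $\alpha=1+2e^{-\alpha}$. We give a deterministic
$\alpha$-approximation algorithm for explicit scenario trees of any depth. We also
give a randomized rounding algorithm with an expected per-scenario guarantee of
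$\alpha+\epsilon$, which applies to the black-box model. This improves on the
two-stage guarantees $2.2975$ and $2.4957$ of Byrka \& Srinivasan and on the other
known two-stage bounds. It also improves on the $k$-stage guarantee of Swamy \&
Shmoys, which grows linearly with $k$. Both algorithms come from an online rounding
scheme that loses only the factor $\alpha$, for every facility and every client.
Finally, we show that with two stages the LP relaxation admits no
Lagrangian-multiplier-preserving guarantee below $2$, in contrast to the value $1+2/e$
for one stage.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Facilities often have to be built before the demand for them is known. Stochastic
optimization with recourse models this by revealing the input in stages, according to
a known distribution, and allowing irrevocable purchases in each stage. A basic question
is whether this uncertainty makes a problem harder to approximate. Byrka and Srinivasan
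\cite{BS18} showed that for covering problems such as set cover and vertex cover it
essentially does not. For facility location a gap remained, even with two stages. In
this work we close it.

In the standard \emph{facility location} problem, facilities $\F$ and clients $\D$ lie
in a metric space, and each facility has an opening cost. We open some facilities, and
pay their opening costs plus the distance from every client to its nearest open
facility. Throughout the paper,
\[
 \alpha=1.463\ldots\quad\mbox{denotes the solution of}\quad \alpha=1+2e^{-\alpha}.
\]
No approximation ratio below $\alpha$ is possible unless $P=NP$. This bound is due to
Guha and Khuller \cite{GK99}; see \cite[Theorems 4.12--4.13]{Vyg05} for the version that
assumes only $P\ne NP$. For a long time the best upper bound was $1.488$ \cite{Li13}.
Recently, a rounding algorithm of OpenAI \cite{OAI26}, built on the iterative rounding
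of Byrka et al.\ \cite{BGH26a}, gave $\alpha+\epsilon$ (see also \cite{BGH26b}).
Hajiaghayi, Mahdian and Mirrokni \cite{HMM26} then removed the $\epsilon$.

In the \emph{$k$-stage} problem, information arrives in $k$ rounds. Facilities can be
opened in every round, at prices that depend on what has been revealed so far. The set
of clients becomes known in the last round. A complete history is called a
\emph{scenario}, and the goal is to minimize the expected total cost. The distribution
may be given explicitly as a tree (the \emph{polynomial-scenario} model), or only
through a sampling oracle (the \emph{black-box} model). A risk-averse user may also ask
for a \emph{per-scenario} guarantee. This compares, in every single scenario, the
algorithm's expected cost with the cost of the fractional solution in that scenario.

The case $k=2$ has been studied extensively. The first constant factors appear in
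\cite{RS06,GPRS11,SS06}. Byrka and Srinivasan \cite{BS18} obtained $2.2975$ in the
polynomial-scenario model, and a per-scenario guarantee of $2.4957$ that carries over to
the black-box model. Cai, Yang and Tang \cite{CYT12} refined these to $2.206$ and
$2.425$, and Wu, Du and Xu \cite{WDX15} lowered the per-scenario bound to $2.3613$. For
explicit scenarios, a primal-dual algorithm followed by greedy augmentation gives
$1.8526$ \cite{YZ06,LWW13}. For $k$ stages in the black-box model, the best bound we
know of is $1.858(k-1)+1.52+\epsilon$, due to Swamy and Shmoys \cite{SS12}.

We replace all of these ratios by the optimal one. In Section~\ref{sec:per-scenario} we
obtain a per-scenario guarantee of $\alpha+\epsilon$ for any number of stages. This
gives an $(\alpha+\epsilon)$-approximation in the black-box model for every fixed $k$.
In Section~\ref{sec:explicit} we treat explicit trees, where $k$ may be part of the
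input. There we remove the $\epsilon$, and we obtain a deterministic
$\alpha$-approximation for the expected total cost.

As was done for covering problems in \cite{BS18}, we view the stochastic problem as one
of rounding a fractional solution \emph{online}. Our main contribution, in
Section~\ref{sec:online}, is an online rounding scheme that loses only the factor
$\alpha$. Online rounding for facility location was studied by Lattanzi, Panigrahi and
Svensson \cite{LPS26}. They lose a constant factor for uniform opening costs, and a
factor doubly logarithmic in the aspect ratio for general costs. Our scheme opens an
arriving facility at a rate proportional to the $p$th power of its distance from the
open facilities, where $p=1.439\ldots$. Sampling by distance goes back to Meyerson
\cite{Mey01}, and powers of the distance are familiar from $k$-means++ \cite{AV07}. The
new ingredients are the calibration of the rates to the fractional solution, the choice
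of $p$, and the analysis. The proof is elementary and does not use \cite{OAI26,HMM26},
so it also gives a short proof of the threshold for the standard problem.

One could hope for more. In the standard problem, a fractional solution with opening
cost $F$ and connection cost $C$ can be rounded at cost $\gamma F+(1+2e^{-\gamma})C$,
for every $\gamma\ge1$. Indeed, the threshold is reached in \cite{OAI26,HMM26} by way of
the case $\gamma=1$. In Section~\ref{sec:bifactor} we extend this trade-off to any
number of stages for all $\gamma\ge\alpha$. We also show that it is \emph{false} for
$\gamma=1$: with two stages, the coefficient of $C$ must be at least $2$. So the known
route to the threshold is not available in the stochastic setting. We do not determine
the best trade-off for $1\le\gamma<\alpha$.

\section{Online rounding}
\label{sec:online}

\noindent\textbf{Model:}
We are given a metric $c$ on a set $V$ of $n$ points, with diameter $\Delta$. Distinct
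points may be at distance zero. Write $c(j,S)=\min_{i\in S}c(i,j)$. A sequence of
\emph{offers} $(i_t,y_t)$, $t=1,\ldots,T$, is revealed one at a time, where $i_t\in V$
and $y_t\ge0$. A point may be offered many times. The sequence is arbitrary, but does
not depend on our random choices. Each offer must be accepted or rejected when it
arrives. Let $S_t$ be the set of points accepted among the first $t$ offers.

\begin{theorem}
\label{thm:online}
There is a randomized online algorithm with the following properties.
\begin{description}
\item[(P1)] Each offer $t$ is accepted with probability at most $\alpha y_t$.
\item[(P2)] If $\sum_t y_t\ge1$, then $S_T$ is nonempty with probability one. Moreover,
for every $j\in V$ and all $x_t\in[0,y_t]$ with $\sum_t x_t=1$,
\[
 \E[c(j,S_T)]\le\alpha\sum_t x_t\,c(i_t,j).
\]
\end{description}
\end{theorem}

The algorithm does not use $T$, so (P2) holds for every prefix of the sequence. In
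particular, it can round a fractional solution whose opening variables grow over time,
by treating every increase as an offer. We prove the theorem in
Sections~\ref{sec:scheme}--\ref{sec:distance}, and give a polynomial-time version in
Section~\ref{sec:implementation}. We will use the constants
\[
 g=\alpha-1=2e^{-\alpha}\qquad\mbox{and}\qquad p=\frac{2}{3g}.
\]
The only numerical fact needed for Theorem~\ref{thm:online} is $0<g<1/2$, which also
gives $p>1$.

\subsection{A scheme based on distances}
\label{sec:scheme}

\paragraph{Algorithm.}
Give offer $t$ the \emph{mass} $z_t=\alpha y_t$. If the total mass passes $1$ in the
middle of an offer, split that offer there into two consecutive offers of the same
point. The original offer is accepted if either part is. We index the offers after this
split, and let $t_0$ be the first index with $z_1+\cdots+z_{t_0}=1$ (or $t_0=\infty$ if
there is none).

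\smallskip
\noindent\textbf{Case I: $t\le t_0$.}
Let $\omega$ be uniform in $(0,1]$, drawn once at the start. Accept offer $t$ iff
$z_1+\cdots+z_{t-1}<\omega\le z_1+\cdots+z_t$.

\smallskip
Thus exactly one of the first $t_0$ offers is accepted, as in the procedure used for
vertex cover in \cite{BS18}. For $t>t_0$, let $R_t=c(i_t,S_{t-1})$. The probability and
the expectation in the next two cases are \emph{unconditional}: they are taken over all
earlier random choices, and so they depend only on the offers seen so far.

\smallskip
\noindent\textbf{Case II(a): $t>t_0$ and $z_t\ge\Pr[R_t>0]$.}
Accept offer $t$ iff $R_t>0$.

\smallskip
\noindent\textbf{Case II(b): $t>t_0$ and $z_t<\Pr[R_t>0]$.}
Let $\tau_t\ge0$ be the number satisfying
\begin{equation}
\label{eq:tau}
 \E\left[1-\exp(-\tau_tR_t^p)\right]=z_t .
\end{equation}
Given $S_{t-1}$, accept offer $t$ with probability $1-\exp(-\tau_tR_t^p)$.

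\smallskip
As $\tau_t$ goes from $0$ to $\infty$, the left side of (\ref{eq:tau}) increases
continuously from $0$ to $\Pr[R_t>0]$. So $\tau_t$ is well defined. Property (P1) and
the first sentence of (P2) are immediate. It remains to bound the expected distance.

\paragraph{A note on the exponent.}
The following example is only motivation. Suppose $j$ sees many tiny offers with
$\sum_ty_t=1$, at distance $1$ from $j$ and $2$ from each other. Suppose also that an
already open facility is at distance $r$ from all of them, and $1+r$ from $j$. For $r=2$
the offers are accepted independently, and $j$ pays $1+2e^{-\alpha}=\alpha$ in the
limit, whatever the exponent. Our $p$ is the exponent that makes $r=2$ a stationary
point of this cost.

\subsection{The potential function}
\label{sec:potential}

We will follow a potential that depends on the current distance $D\ge0$ from $j$ to the
accepted points, and on a deterministic \emph{clock} $u\in[0,\alpha]$. Define
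\[
 h(u)=g(e^u-1),\qquad b(u)=\frac{(u-1)e^u+1}{3},\qquad L_u(D)=h(u)+b(u)(D-3),
\]
\[
 \Phi_u(D)=\min\{D-\alpha,\ L_u(D)\}-gu .
\]
An offer at distance $d$ from $j$ will advance the clock at speed
\[
 \sigma(d)=\frac1g\,\max_{x\ge d}\ (2x)^p(\alpha-x)_+,
\]
where $a_+=\max\{a,0\}$. The function $\sigma$ is continuous and bounded on
$[0,\infty)$, and it vanishes on $[\alpha,\infty)$.

\begin{lemma}
\label{lem:phi}
The following hold for all $u\in[0,\alpha]$.
\begin{enumerate}
\item[(i)] $\Phi_u$ is nondecreasing and $1$-Lipschitz. Also,
$\Phi_0(D)=-(\alpha-D)_+$ and $\Phi_\alpha(D)=D-\alpha^2$.
\item[(ii)] If $D\ge\alpha$, then $L_u(D)\ge0$. If $D\le\alpha$, then
$\Phi_u(D)=D-\alpha-gu$.
\item[(iii)] $\displaystyle
\frac{\partial}{\partial u}L_u(D)-g\le\Bigl(1+\frac{D-3}{3g}\Bigr)L_u(D)$ for all $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $h(0)=b(0)=0$. Since $ge^\alpha=2$, we have $h(\alpha)=2-g$ and $b(\alpha)=1$.
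Hence $L_0(D)=0$ and $L_\alpha(D)=D-\alpha$. Also $b'(u)=ue^u/3\ge0$, so
$0\le b(u)\le1$. Together with $\alpha+g\alpha=\alpha^2$, this proves (i).

The function $u\mapsto L_u(\alpha)$ vanishes at $u=0$ and at $u=\alpha$. Its derivative
$e^u(g-(3-\alpha)u/3)$ changes sign once, from positive to negative. So
$L_u(\alpha)\ge0$ on $[0,\alpha]$. Since the slope of $L_u$ lies in $[0,1]$, we get
$L_u(D)\ge0$ for $D\ge\alpha$, and $L_u(D)\ge D-\alpha$ for $D\le\alpha$. This proves
(ii).

Finally, $h'=h+g$ and $b'=b+h/(3g)$. Therefore
\[
 \frac{\partial}{\partial u}L_u(D)-g=L_u(D)+\frac{D-3}{3g}\,h(u)
 =\Bigl(1+\frac{D-3}{3g}\Bigr)L_u(D)-\frac{b(u)(D-3)^2}{3g},
\]
which proves (iii).
\end{proof}

The value of $p$ enters through the next inequality.

\begin{lemma}
\label{lem:speed}
If $0\le d\le\alpha\le D$, then
$\displaystyle\sigma(d)\Bigl(1+\frac{D-3}{3g}\Bigr)\le(D-d)^p$.
\end{lemma}

\begin{proof}
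Let $x\in[d,\alpha]$ attain the maximum in the definition of $\sigma(d)$. Put
\[
 X=1+\frac{D-3}{3g},\qquad Y=\frac{\alpha-x}{g},\qquad
 Z=1+\frac{1-x}{2-3g},\qquad \mu=\frac{g}{2-3g}.
\]
We may assume $X\ge0$, since otherwise the claim is trivial. We have $Y\ge0$, and
$0<\mu<1$ because $g<1/2$. In each of the next three lines, the equality follows by
substitution, and the inequality is the weighted AM--GM inequality:
\begin{align*}
 Z&=\mu Y+(1-\mu)\ \ge\ Y^{\mu},\\
 \frac{D-x}{2}&=\frac1p\,X+\Bigl(1-\frac1p\Bigr)Z\ \ge\ X^{1/p}Z^{1-1/p},\\
 1&=\frac{x+gY}{1+g}\ \ge\ (xY^g)^{1/(1+g)}.
\end{align*}
Since $(p-1)\mu=1/3$ and $pg=2/3$, we obtain
\[
 (D-d)^p\ge(D-x)^p\ge2^pXZ^{p-1}\ge2^pXY^{1/3}\ge2^pXY^{1/3}(xY^g)^p=(2x)^pYX=\sigma(d)X.
 \qedhere
\]
\end{proof}

We now bound the effect of a single offer. The lemma says that the potential can pay a
reward of $\alpha-d$ whenever an offer at distance $d$ from $j$ is accepted.

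\begin{lemma}
\label{lem:step}
Let $D,d,r,\theta,u\ge0$ satisfy $|r-D|\le d$ and $u':=u+\theta\sigma(d)\le\alpha$. Let
$q=1-\exp(-\theta r^p)$. Then
\begin{equation}
\label{eq:step}
 (1-q)\,\Phi_{u'}(D)+q\,\bigl(\Phi_{u'}(\min\{D,d\})+\alpha-d\bigr)\le\Phi_u(D).
\end{equation}
\end{lemma}

\begin{proof}
If $d\ge\alpha$, then $u'=u$, and the claim follows since $\Phi_u$ is nondecreasing. So
let $d<\alpha$. By Lemma~\ref{lem:phi}(ii), the left side of (\ref{eq:step}) equals
\begin{equation}
\label{eq:lhs}
 (1-q)\min\{D-\alpha,\ L_{u'}(D)\}-q\,(d-D)_+-gu'.
\end{equation}

\noindent\textbf{Case 1.} $D-\alpha\le L_u(D)$.
Let $x=\max\{D,d\}$. Bounding the minimum by its first term shows that (\ref{eq:lhs}) is
at most $D-\alpha+q(\alpha-x)-gu'$. Since $q\le\theta r^p$ and $r\le D+d\le2x$,
\[
 q(\alpha-x)\le\theta(2x)^p(\alpha-x)_+\le\theta g\sigma(d)=g(u'-u).
\]
So (\ref{eq:lhs}) is at most $D-\alpha-gu=\Phi_u(D)$.

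\smallskip
\noindent\textbf{Case 2.} $D-\alpha>L_u(D)$.
By Lemma~\ref{lem:phi}(ii) we have $D>\alpha>d$. For $s\in[0,\theta]$, write
$v=u+s\sigma(d)$ and
\[
 G(s)=e^{-sr^p}L_v(D)-gv .
\]
Then $G(0)=\Phi_u(D)$, and (\ref{eq:lhs}) is at most $G(\theta)$. Using $e^{-sr^p}\le1$
and then Lemma~\ref{lem:phi}(iii), we get
\begin{align*}
 G'(s)&\le e^{-sr^p}\Bigl[\sigma(d)\Bigl(\frac{\partial}{\partial v}L_v(D)-g\Bigr)-r^pL_v(D)\Bigr]\\
 &\le e^{-sr^p}L_v(D)\Bigl[\sigma(d)\Bigl(1+\frac{D-3}{3g}\Bigr)-r^p\Bigr].
\end{align*}
Here $L_v(D)\ge0$ by Lemma~\ref{lem:phi}(ii). The last bracket is nonpositive by
Lemma~\ref{lem:speed}, because $r\ge D-d$. Hence $G(\theta)\le G(0)$.
\end{proof}

\subsection{Bounding the expected distance}
\label{sec:distance}

Assume that the total mass is at least $1$, and fix $j\in V$. Let $d_t=c(i_t,j)$, and
let $D_t=c(j,S_t)$ for $t\ge t_0$. The algorithm does not depend on the unit of length,
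but the potential does. We will choose the unit to suit $j$.

\begin{lemma}
\label{lem:distance}
Let $m_t\in[0,z_t]$ for all $t$, and suppose that $M=\sum_tm_t\le\alpha$. Then
\[
 \E[D_T]\le\sum_tm_td_t+(\alpha-M)\Delta .
\]
\end{lemma}

\begin{proof}
Let $\rho$ be the minimum of $\Delta$ and of the distances $d_t$ of all offers in
Case~II(a). After such an offer we always have $c(i_t,S_t)=0$. So $D_T\le\rho$ with
probability one, and we may assume $\rho>0$.

For each offer in Case~II(b), use continuity to choose $\theta_t\in[0,\tau_t]$ with
\[
 \E[1-\exp(-\theta_tR_t^p)]=m_t .
\]
Let $\theta_t=0$ for all other offers. The function
\[
 U(\ell)=\sum_t\theta_t\,\ell^p\,\sigma(d_t/\ell)
\]
is continuous for $\ell>0$, and tends to $0$ as $\ell\to0$. If
$U(\rho/\alpha)\le\alpha$, take $\ell=\rho/\alpha$. Otherwise, take
$\ell\in(0,\rho/\alpha)$ with $U(\ell)=\alpha$. Now divide all distances by $\ell$, and
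multiply all $\tau_t$ and $\theta_t$ by $\ell^p$. This affects neither the algorithm nor
the claim, so we may assume $\ell=1$. Setting $u_t=\sum_{s\le t}\theta_s\sigma(d_s)$, we
then have
\begin{equation}
\label{eq:scale}
 u_T\le\alpha\le\rho,\quad\mbox{and at least one of these two inequalities is an equality.}
\end{equation}

At time $t_0$ the clock is $0$, and offer $t\le t_0$ is the accepted one with
probability $z_t$. By Lemma~\ref{lem:phi}(i),
\begin{equation}
\label{eq:start}
 \E[\Phi_0(D_{t_0})]=-\sum_{t\le t_0}z_t(\alpha-d_t)_+\le-\sum_{t\le t_0}m_t(\alpha-d_t).
\end{equation}
We claim that for every $t>t_0$,
\begin{equation}
\label{eq:drift}
 \E[\Phi_{u_t}(D_t)]+m_t(\alpha-d_t)\le\E[\Phi_{u_{t-1}}(D_{t-1})].
\end{equation}
In Case~II(a) this holds because $u_t=u_{t-1}$, $D_t\le D_{t-1}$ and
$d_t\ge\rho\ge\alpha$. In Case~II(b), condition on $S_{t-1}$. The triangle inequality
gives $|R_t-D_{t-1}|\le d_t$. The offer is accepted with probability at least
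$q=1-\exp(-\theta_tR_t^p)$, and then $D_t=\min\{D_{t-1},d_t\}$. Since $\Phi_{u_t}$ is
nondecreasing, Lemma~\ref{lem:step} yields
\[
 \E[\Phi_{u_t}(D_t)\mid S_{t-1}]+q(\alpha-d_t)\le\Phi_{u_{t-1}}(D_{t-1}).
\]
As $\E[q]=m_t$, taking expectations proves (\ref{eq:drift}).

Adding up (\ref{eq:start}) and (\ref{eq:drift}), we get
$\E[\Phi_{u_T}(D_T)]\le\sum_tm_td_t-\alpha M$. Next, we use (\ref{eq:scale}) to check
that $\Phi_{u_T}(D_T)\ge D_T-\alpha^2$. If $u_T=\alpha$, this is
Lemma~\ref{lem:phi}(i). Otherwise $D_T\le\rho=\alpha$, and Lemma~\ref{lem:phi}(ii) gives
$\Phi_{u_T}(D_T)=D_T-\alpha-gu_T\ge D_T-\alpha^2$. Thus
\[
 \E[D_T]\le\sum_tm_td_t+(\alpha-M)\alpha,
\]
and the lemma follows from $\alpha\le\rho\le\Delta$.
\end{proof}

Now take $m_t=\alpha x_t$, dividing this amount proportionally between the two parts of
the split offer. Then $M=\alpha$, and we obtain (P2). This completes the proof of
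Theorem~\ref{thm:online}.

\subsection{A polynomial-time implementation}
\label{sec:implementation}

Equation (\ref{eq:tau}) refers to the distribution of $S_{t-1}$, whose support can be
exponentially large. However, the left side of (\ref{eq:drift}) depends on our decision
only through the joint distribution of that decision and the single number $D_{t-1}$.
We can therefore keep the support small by choosing a vertex of a suitable polytope, in
the spirit of Koller and Megiddo \cite{KM94}.

\begin{theorem}
\label{thm:efficient}
Suppose that the data are rational, and that $\epsilon\in(0,1/2]$ and an upper bound $T$
on the number of offers are given. There is an online algorithm that satisfies (P1), and
satisfies (P2) up to an additive $\epsilon\Delta$. It runs in time polynomial in the
input size, $T$ and $\log(1/\epsilon)$.

Its only randomness is a seed drawn uniformly from a set $\{1,\ldots,N\}$ at the start.
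It deterministically maintains a partition of the seeds into intervals on which all
decisions so far are constant, and each offer adds at most $n^2+1$ breakpoints to this
partition.
\end{theorem}

\begin{proof}
Let $N$ be the least power of two with $N\ge T(n^2+3)/\epsilon$. As the mass $z_t$, use
a nonnegative multiple of $1/N$ in $[\alpha y_t-2/N,\ \alpha y_t]$. If $\sum_ty_t\ge1$,
then the total mass is at least $\alpha-2T/N>1$. Case~I can now be executed exactly,
with $\omega$ equal to the seed divided by $N$, and it adds at most one breakpoint.
Case~II(a) can also be recognized and executed exactly, and it adds none.

Consider Case~II(b). For an interval $I$ of the current partition, let $S_I$ be its set
of accepted points. Define $\tau_t$ by (\ref{eq:tau}) for the current distribution, and
let $q_I^*=1-\exp(-\tau_tc(i_t,S_I)^p)$. We first compute rationals $q_I\ge0$ with
$q_I^*-1/N\le q_I\le q_I^*$. To see that this takes polynomial time, let $c_{\min}$ be
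the least positive distance. Since $z_t\le\Pr[R_t>0]-1/N$, we have
$\tau_t\le(\ln N)/c_{\min}^p$. The left side of (\ref{eq:tau}) is $\Delta^p$-Lipschitz
in $\tau_t$, so bisection solves (\ref{eq:tau}) with error at most $N^{-3}$ in
polynomial time. Each interval has probability at least $1/N$, and each $q_I^*$ is
nondecreasing in $\tau_t$. So this determines every $q_I^*$ to within $N^{-2}$.

Next, compute a vertex $(a_I)$ of the polytope given by $0\le a_I\le|I|$ and
\[
 \sum_{I:\,c(j,S_I)=D}a_I=\sum_{I:\,c(j,S_I)=D}|I|\,q_I
 \qquad\forall j\in V\ \ \forall D\in\{c(i,j):i\in V\}.
\]
The polytope contains the point $(|I|q_I)$ and has at most $n^2$ equations. So all but
at most $n^2$ of the $a_I$ equal $0$ or $|I|$. Accept the offer on the first
$\lfloor a_I\rfloor$ seeds of each interval $I$. This adds at most $n^2$ breakpoints.

Fix $j$, and compare this step with the exact rule of Case~II(b), applied to the same
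distribution of $S_{t-1}$. For each $D$, the probability of the event ``$D_{t-1}=D$ and
the offer is accepted'' has not increased. The total decrease, over all $D$, is at most
$(n^2+1)/N$. In particular (P1) holds. Since $\Phi_{u_t}$ is $1$-Lipschitz,
(\ref{eq:drift}) holds up to an additive $(n^2+1)\Delta/N$. The rest of the proof of
Lemma~\ref{lem:distance} is unchanged. We apply it with $m_t=\min\{\alpha x_t,z_t\}$,
for which $\alpha-M\le2T/N$. The total additive error is at most
$T(n^2+3)\Delta/N\le\epsilon\Delta$.
\end{proof}

\section{Stochastic Facility Location}
\label{sec:stochastic}

We now apply the rounding scheme to the $k$-stage problem.
Section~\ref{sec:per-scenario} gives the per-scenario guarantee and treats the black-box
model. Section~\ref{sec:explicit} sharpens the result for explicit trees.
Section~\ref{sec:bifactor} considers separate factors for the opening and connection
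costs.

\subsection{General setting}

Let $V=\F\cup\D$, and let $n$ and $\Delta$ be as before. The possible histories form a
rooted tree with $k$ levels. At node $v$, facility $i$ can be opened at cost
$f_i^v\ge0$. Each leaf $A$ is a scenario, with probability $\pi_A$, client set
$\D_A\subseteq\D$, and root-to-leaf path $P(A)$. A \emph{policy} chooses a set of
facilities at every node. In scenario $A$ it pays for the facilities chosen along
$P(A)$, and connects each client of $\D_A$ to the nearest of them. As in \cite{BS18},
demands are $0$ or $1$. We scale so that all costs and distances are integers.

The standard LP relaxation is to minimize $\sum_A\pi_A\Val_A$, where
\[
 \Val_A=\sum_{v\in P(A)}\sum_{i\in\F}f_i^vy_{v,i}+\sum_{j\in\D_A}\sum_{i\in\F}c(i,j)\,x_{A,ij},
\]
subject to $x,y\ge0$ and
\[
 \sum_ix_{A,ij}=1\quad\forall A\ \forall j\in\D_A;\qquad
 x_{A,ij}\le\sum_{v\in P(A)}y_{v,i}\quad\forall i\ \forall A\ \forall j\in\D_A .
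\]

\subsection{Per-scenario bounds and the black-box model}
\label{sec:per-scenario}

Fix a feasible fractional solution and $\epsilon\in(0,1/2]$. We need to see the values
$y_{v,i}$ only on reaching node $v$.

\paragraph{Algorithm.}
Run the algorithm of Theorem~\ref{thm:efficient} with $T=kn$ and accuracy
$\epsilon/(n(\Delta+1))$. At node $v$, give it the offers $(i,y_{v,i})$ for $i\in\F$, in
a fixed order, and open the facilities that it accepts. Separately, open every facility
with $f_i^v=0$.

\paragraph{Analysis.}
Once the scenario is fixed, so is the sequence of offers. The guarantees of
Section~\ref{sec:online} therefore apply in each scenario.

\begin{theorem}
\label{thm:per-scenario}
For any number of stages, this algorithm always produces a feasible solution, and its
expected cost in each scenario $A$ is at most $(\alpha+\epsilon)\Val_A$. Its running
time is polynomial in $\log(1/\epsilon)$ and in the size of the metric and of the data
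along $P(A)$.
\end{theorem}

\begin{proof}
Let $f_t$ be the opening cost attached to offer $t$. By (P1), the expected opening cost
is at most $\alpha\sum_tf_ty_t$. For a client $j\in\D_A$, divide each $x_{A,ij}$ among
the $k$ offers of facility $i$, so as to get values $x_t\in[0,y_t]$ with $\sum_tx_t=1$.
By (P2), some facility is open, and the expected connection cost of $j$ is at most
$\alpha\sum_ic(i,j)x_{A,ij}+\epsilon/n$. So the expected total cost is at most
$\alpha\Val_A+\epsilon$. This suffices if $\Val_A\ge1$.

Suppose $\Val_A<1$. For each client $j$ we have
$\sum_tx_t(f_t+c(i_t,j))\le\Val_A<1$. By integrality, some offer has $f_t=c(i_t,j)=0$,
and we open that facility. So there is no connection cost, and the expected total cost
is at most $\alpha\Val_A$.
\end{proof}

In the black-box model, an oracle samples the future conditioned on any given history.
We also know a bound $\Lambda$ on the factor by which opening costs can grow from one
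stage to the next. For fixed $k$, Swamy and Shmoys \cite{SS12} show how to generate,
stage by stage, a feasible solution of the LP whose value is with high probability at
most $1+\epsilon$ times the optimum. Their algorithm runs in time polynomial in the
input size, $\Lambda$ and $1/\epsilon$. We run it on its own fractional decisions, so
that its output does not depend on our seed, and round the output by
Theorem~\ref{thm:per-scenario}.

\begin{corollary}
For every fixed $k$, there is a randomized algorithm for $k$-stage facility location in
the black-box model whose expected cost is, with high probability over the samples, at
most $\alpha+\epsilon$ times the optimum. It runs in time polynomial in the input size,
$\Lambda$ and $1/\epsilon$.
\end{corollary}

\subsection{Minimizing expected cost: explicit scenario trees}
\label{sec:explicit}

When the tree is explicit, we can list all the policies that the algorithm might use.
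Moreover, $\epsilon$ can be exponentially small, and this lets us remove it altogether.
For the latter we use a special case of the main theorem of Nesterenko and Waldschmidt
\cite{NW96}: for every real $\xi\ne0$ there is a constant $\kappa$ such that
\begin{equation}
\label{eq:nw}
 |\xi-\lambda|+|e^{\xi}-\lambda'|\ge\exp(-\kappa\log^2H)
\end{equation}
for all $H\ge3$ and all positive rationals $\lambda,\lambda'$ whose numerators and
denominators are at most $H$.

\begin{theorem}
\label{thm:explicit}
Given an explicit scenario tree of any depth and a rational feasible fractional
solution, we can compute in deterministic polynomial time a distribution over policies
whose expected cost in each scenario $A$ is at most $\alpha\Val_A$. Consequently,
multi-stage facility location has a deterministic $\alpha$-approximation algorithm in
the polynomial-scenario model.
\end{theorem}

\begin{proof}
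Run the algorithm of Section~\ref{sec:per-scenario} along every path of the tree. Its
decisions at a node depend only on the seed and on the path to that node, so each seed
defines a policy. Each node adds at most $n(n^2+1)$ breakpoints to the partition
inherited from its parent. Seeds that are not separated by any breakpoint define the
same policy. We thus obtain a list of policies whose length is bounded by a polynomial
in the input size, independently of $\epsilon$.

By linear programming, find the least $\lambda\ge0$ for which some distribution on this
list has expected cost at most $\lambda\Val_A$ in every scenario $A$.
Theorem~\ref{thm:per-scenario} gives $\lambda\le\alpha+\epsilon$. The size of this
linear program is also bounded independently of $\epsilon$. So $\lambda$ is a rational
with at most $Q$ bits, where $Q$ is a fixed polynomial in the input size.

Suppose $\lambda>\alpha$. Apply (\ref{eq:nw}) with $\xi=\alpha$ and
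$\lambda'=2/(\lambda-1)$. Since $e^\alpha=2/(\alpha-1)$, the left side is $O(\epsilon)$,
while the right side is $\exp(-O(Q^2))$. This is impossible if we take
$\epsilon=2^{-\kappa'Q^2}$ for a large enough constant $\kappa'$. With this choice,
$\lambda\le\alpha$ and the running time is polynomial.

For the last claim, start from an optimal fractional solution, and return the policy on
the list with the least expected cost.
\end{proof}

The standard problem is a special case of the $k$-stage problem for every $k$. So the
constant $\alpha$ cannot be improved for any $k$ unless $P=NP$ \cite{GK99,Vyg05}.

\subsection{Bifactor guarantees}
\label{sec:bifactor}

Write the value of a fractional solution as $F+C$, where $F$ is its expected opening
cost and $C$ is its expected connection cost. Opening extra facilities is a standard way
to trade one against the other \cite{CG05,MYZ06}. We sample the extra facilities from
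the fractional solution, as is also done in \cite{HMM26}.

\begin{corollary}
\label{cor:bifactor}
For every $\gamma\ge\alpha$, Theorem~\ref{thm:online} holds with the factor $\gamma$ in
(P1) and the factor $1+2e^{-\gamma}$ in (P2). Hence, for any number of stages, some
policy has expected cost at most $\gamma F+(1+2e^{-\gamma})C$.
\end{corollary}

\begin{proof}
Independently of the scheme, give each offer $t$ an independent Poisson number of marks
with mean $(\gamma-\alpha)y_t$, and accept the marked offers as well. Then offer $t$ is
accepted with probability at most $\gamma y_t$. Fix $j$ and $x$, and let
$C_j=\sum_tx_tc(i_t,j)$. For the analysis, keep each mark of offer $t$ with probability
$x_t/y_t$. With probability $1-e^{\alpha-\gamma}$ some mark is kept, and then a
uniformly random kept mark belongs to offer $t$ with probability $x_t$. Otherwise we use
$S_T$. The expected distance is at most
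\[
 (1-e^{\alpha-\gamma})C_j+e^{\alpha-\gamma}\alpha C_j=(1+2e^{-\gamma})C_j .
\]
The second claim follows by presenting the offers along the tree, as in
Section~\ref{sec:per-scenario}.
\end{proof}

This matches the bifactor hardness bound known for one stage \cite{JMS02}. With one
stage, the same trade-off holds down to $\gamma=1$ \cite{OAI26,HMM26}, where it is
called a Lagrangian-multiplier-preserving guarantee. We finish by showing that it does
not do so with two stages.

\begin{theorem}
\label{thm:lmp}
For every $\lambda<2$ there are a $2$-stage instance and a feasible fractional solution
for which every policy has expected cost greater than $F+\lambda C$.
\end{theorem}

\begin{proof}
Take integers $K,s\ge2$, and put $B=s^2$ and $\delta=3/s$. Let $H_1,\ldots,H_K$ be
disjoint sets of \emph{hubs} with $|H_l|=B^l$, and let $H$ be their union. The
facilities are the hubs and the \emph{tuples} in $H_1\times\cdots\times H_K$. A tuple is
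at distance $1$ from each of its $K$ hubs. All other pairs of distinct points are at
distance $2$. In every scenario there is one client at each hub.

A scenario is generated as follows. Take the complete $B$-ary tree of depth $K$.
Independently for $l=1,\ldots,K$, place the hubs of $H_l$ on the nodes at depth $l$ by a
uniformly random bijection. The $B^K$ tuples read along the root-to-leaf paths are
called \emph{available}. In Stage~I, each hub costs $2-\delta$. In Stage~II, each
available tuple costs $2$. All other opening costs are $2|H|+3$. An optimal policy never
pays such a cost, since one available tuple serves all clients at a total cost of at
most $2|H|+2$.

The fractional solution opens each hub of $H_l$ to the extent $1-B^{-l}$ in Stage~I, and
each available tuple to the extent $B^{-K}$ in Stage~II. The client at a hub of $H_l$
gets its missing $B^{-l}$ from the $B^{K-l}$ available tuples that contain this hub.
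Thus
\[
 F=(2-\delta)(|H|-K)+2\qquad\mbox{and}\qquad C=K .
\]

We show that an optimal policy costs at least $(2-\delta)|H|$. Let $W$ be the number of
hubs that it leaves closed in Stage~I; we may assume $W>0$. Call a level $l$ \emph{low}
if $B^l<W/s$, \emph{high} if $B^l\ge Ws$, and \emph{middle} otherwise. There is at most
one middle level, since $B=s^2$. Call a closed hub \emph{exceptional} if it is on a low
level, or if it is on a high level and has a closed proper descendant in the $B$-ary
tree. The low levels contain at most $2W/s$ hubs. A given hub of $H_l$ is an ancestor of
a given deeper hub with probability $B^{-l}$. So a closed hub on a high level is
exceptional with probability at most $WB^{-l}\le1/s$. The expected number of exceptional
hubs is therefore at most $3W/s=\delta W$.

An available tuple contains at most two closed hubs that are not exceptional: one on the
middle level, and its deepest closed hub. Let $O$ be the number of tuples opened in
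Stage~II. The client at a closed hub pays $1$ if an open tuple contains that hub, and
$2$ otherwise. Hence the expected cost of the policy is at least
\[
 (2-\delta)(|H|-W)+2\,\E[O]+\bigl(2W-2\,\E[O]-\delta W\bigr)=(2-\delta)|H|
 =F+\Bigl(2-\frac3s-\frac2K\Bigr)C .
\]
Taking $s$ and $K$ large completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AV07}
D.~Arthur and S.~Vassilvitskii.
\newblock $k$-means++: the advantages of careful seeding.
\newblock {\em Proceedings, 18th SODA}, pages 1027--1035, 2007.

\bibitem{BGH26a}
J.~Byrka, Y.~Guo, Y.~Hu, S.~Li, C.~Wan, and Z.~Wang.
\newblock $k$-Clustering via iterative randomized rounding.
\newblock Preprint, 2026.

\bibitem{BGH26b}
J.~Byrka, Y.~Guo, Y.~S. Hu, S.~Li, Y.~Shin, P.~Vajanopath, C.~Wan, and Z.~Wang.
\newblock Iterative randomized rounding for $k$-median in general and Euclidean metrics.
\newblock arXiv:2610.31229, 2026.

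\bibitem{BS18}
J.~Byrka and A.~Srinivasan.
\newblock Approximation algorithms for stochastic and risk-averse optimization.
\newblock {\em SIAM J. Discrete Math.}, 32(1):44--63, 2018. arXiv:1712.06996.

\bibitem{CYT12}
S.~Cai, W.~Yang, and Y.~Tang.
\newblock Approximating soft-capacitated facility location problem with uncertainty.
\newblock arXiv:1207.0271, 2012.

\bibitem{CG05}
M.~Charikar and S.~Guha.
\newblock Improved combinatorial algorithms for facility location problems.
\newblock {\em SIAM J. Comput.}, 34(4):803--824, 2005.

\bibitem{GK99}
S.~Guha and S.~Khuller.
\newblock Greedy strikes back: improved facility location algorithms.
\newblock {\em J. Algorithms}, 31(1):228--248, 1999.

\bibitem{GPRS11}
A.~Gupta, M.~P\'al, R.~Ravi, and A.~Sinha.
\newblock Sampling and cost-sharing: approximation algorithms for stochastic optimization problems.
\newblock {\em SIAM J. Comput.}, 40(5):1361--1401, 2011.

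\bibitem{HMM26}
M.~Hajiaghayi, M.~Mahdian, and V.~Mirrokni.
\newblock Metric facility location at the approximation threshold.
\newblock arXiv:2611.35229, 2026.

\bibitem{JMS02}
K.~Jain, M.~Mahdian, and A.~Saberi.
\newblock A new greedy approach for facility location problems.
\newblock {\em Proceedings, 34th STOC}, pages 731--740, 2002.

\bibitem{KM94}
D.~Koller and N.~Megiddo.
\newblock Constructing small sample spaces satisfying given constraints.
\newblock {\em SIAM J. Discrete Math.}, 7(2):260--274, 1994.

\bibitem{LPS26}
S.~Lattanzi, D.~Panigrahi, and O.~Svensson.
\newblock Online rounding and learning augmented algorithms for facility location.
\newblock {\em Proceedings, ICLR}, 2026.

\bibitem{LWW13}
G.~Li, Z.~Wang, and C.~Wu.
\newblock Approximation algorithms for the stochastic priority facility location problem.
\newblock {\em Optimization}, 62(7):919--928, 2013.

\bibitem{Li13}
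S.~Li.
\newblock A 1.488 approximation algorithm for the uncapacitated facility location problem.
\newblock {\em Information and Computation}, 222:45--58, 2013.

\bibitem{MYZ06}
M.~Mahdian, Y.~Ye, and J.~Zhang.
\newblock Approximation algorithms for metric facility location problems.
\newblock {\em SIAM J. Comput.}, 36(2):411--432, 2006.

\bibitem{Mey01}
A.~Meyerson.
\newblock Online facility location.
\newblock {\em Proceedings, 42nd FOCS}, pages 426--431, 2001.

\bibitem{NW96}
Yu.~Nesterenko and M.~Waldschmidt.
\newblock On the approximation of the values of exponential function and logarithm by algebraic numbers.
\newblock {\em Mat. Zapiski}, 2:23--42, 1996. arXiv:math/0002047.

\bibitem{OAI26}
OpenAI.
\newblock The approximation threshold for metric $k$-median.
\newblock Preprint, \texttt{github.com/openai/math}, 2026.

\bibitem{RS06}
R.~Ravi and A.~Sinha.
\newblock Hedging uncertainty: approximation algorithms for stochastic optimization problems.
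\newblock {\em Mathematical Programming}, 108(1):97--114, 2006.

\bibitem{SS06}
D.~B. Shmoys and C.~Swamy.
\newblock An approximation scheme for stochastic linear programming and its application to stochastic integer programs.
\newblock {\em JACM}, 53(6):978--1012, 2006.

\bibitem{SS12}
C.~Swamy and D.~B. Shmoys.
\newblock Sampling-based approximation algorithms for multistage stochastic optimization.
\newblock {\em SIAM J. Comput.}, 41(4):975--1004, 2012.

\bibitem{Vyg05}
J.~Vygen.
\newblock {\em Approximation Algorithms for Facility Location Problems}.
\newblock Lecture notes, Research Institute for Discrete Mathematics, University of Bonn, 2005.

\bibitem{WDX15}
C.~Wu, D.~Du, and D.~Xu.
\newblock An improved per-scenario bound for the two-stage stochastic facility location problem.
\newblock {\em Science China Mathematics}, 58:213--220, 2015.

\bibitem{YZ06}
Y.~Ye and J.~Zhang.
\newblock An approximation algorithm for the dynamic facility location problem.
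\newblock In {\em Combinatorial Optimization in Communication Networks}, pages 623--637. Springer, 2006.

\end{thebibliography}

\end{document}
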